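# A finite maximal code that is not commutatively prefix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every finite alphabet with at least two letters, we construct a finite maximal code that is not commutatively equivalent to a prefix code. This disproves Schützenberger's commutative equivalence conjecture for finite maximal codes, and hence also his factorization conjecture. The construction resembles the switching method of Szabó and Lagarias–Szabó for cyclic groups. It is explicit and can be checked by hand.

## 1. Introduction

Let $A$ be a finite alphabet, $A^*$ the set of words over $A$, and $1$ the empty word. A set $C$ of nonempty words is a *code* if every word has at most one factorization into words of $C$. It is *maximal* if it lies in no larger code over $A$. It is a *prefix code* if none of its words is a proper prefix of another.

We identify a finite set of words with its sum in the ring $\mathbb Z\langle A\rangle$ of noncommutative polynomials. The commutative image of a polynomial $X$ is written $\overline X$. A finite code $C$ is *commutatively prefix* if $\overline C=\overline X$ for some prefix code $X$. Equivalently, the letters inside each codeword can be rearranged so as to give a prefix code of the same size.

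The following conjectures of Schützenberger are central open problems in the theory of codes. See [1, 3, 6] for their history, and [10, 13] for the origin of the second.

**Factorization conjecture.** For every finite maximal code $C$ there are finite sets $P,S\subset A^*$ such that
$$C-1=P(A-1)S. \tag{1}$$

**Commutative equivalence conjecture.** Every finite maximal code is commutatively prefix.

The first conjecture implies the second.

### Previous results

Schützenberger [13] proved that, for a finite maximal code, the quotient
$$F_C=\frac{\overline C-1}{\overline A-1}$$
is a polynomial. The strongest general result is due to Reutenauer [12]: equation (1) always has a solution with $P,S\in\mathbb Z\langle A\rangle$. What remained in question was the sign of the coefficients.

Over $\{a,b\}$, the factorization conjecture is known when every codeword has at most one occurrence of $b$ (Restivo [11]), at most two (De Felice and Reutenauer [7]), or at most three (De Felice [4]). It is also known for four occurrences when $a^p\in C$ with $p$ prime (De Felice [5]). Kraizberg [8] recently proved a weak form of commutative equivalence.

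In the negative direction, Shor [14] found a finite code that is not commutatively prefix, and Cordero [2] found others. These codes are not maximal, and a finite code need not lie in any finite maximal code [11]. They therefore leave both conjectures open.

### New results

**Theorem 1.** *Let $A$ be a finite alphabet with at least two letters, and let $N\ge1$. There is a finite maximal code $C$ over $A$ such that $F_C$ has a coefficient equal to $-N$. This code is not commutatively prefix, and it has no factorization (1) in which $P$ and $S$ have nonnegative coefficients.*

Thus both conjectures are false over every such alphabet. For $A=\{a,b\}$ and $N=1$, the construction gives a code with 3257 words for which $a^{12}b^{40}$ has coefficient $-1$ in $F_C$.

The second conjecture was motivated by coding with unequal letter costs [10]. In that setting we obtain the following.

**Corollary 2.** *There are positive integer costs for two letters, and a finite source, such that some uniquely decipherable code attains the entropy lower bound on average cost exactly, while every prefix code has strictly larger average cost.*

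### The idea

Our construction resembles the way Lagarias and Szabó [9], following Szabó [15], disprove Tijdeman's conjecture in $\mathbb Z/900\mathbb Z$ by *switching*. They keep one tile fixed and start from a standard tiling. They then replace several blocks of translates by other blocks covering the same regions. Each switch preserves the tiling, but together the switches destroy the conjectured structure.

We fix a set $S$ and vary $P$ in the expression $1+P(A-1)S$. Adding a word $w$ to $P$ replaces the block $wS$ by the block $wAS$. Subtracting $w$ performs the reverse switch. We design $S$ so that a reverse switch is possible at a word $w$ where no forward switch was made. This gives $P$ a negative coefficient.

To prepare a reverse switch we need some forward switches, and their contributions tend to cancel the negative terms in $\overline{PS}$. We therefore nest two reverse switches so that they share one forward switch. The resulting coefficient is $-1-1+1$.

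## 2. Preliminaries

We write $X\ge Y$ if all coefficients of $X-Y$ are nonnegative.

Let $X$ be a nonempty finite prefix code and let $T$ be the set of proper prefixes of its words. Then $1+T(A-1)$ is the set of leaves of the tree whose internal nodes are the words of $T$. These leaves include $X$, so
$$1+T(A-1)\ge X. \tag{2}$$

We use the Kraft–McMillan inequality (see [1]): if $\pi$ is a positive probability distribution on $A$, extended multiplicatively to words, then $\pi(X)\le 1$ for every code $X$.

The next lemma is known [12]. We include a proof for completeness.

**Lemma 3.** *Let $P,S\in\mathbb Z\langle A\rangle$ have constant term $1$, and suppose that $C=1+P(A-1)S\ge0$. Then all coefficients of $C$ are $0$ or $1$, and $C$ is a finite maximal code.*

*Proof.* The constant term of $C$ is $0$. Put $\pi(w)=|A|^{-|w|}$ and extend $\pi$ linearly. Since $\pi(A)=1$, we have $\pi(C)=1$.

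Let $X$ be the support of $C$. Inverting $1-C=P(1-A)S$ in the ring of formal power series gives
$$\sum_{w\in A^*}w=S\Big(\sum_{n\ge0}C^n\Big)P.$$
Hence every word belongs to $\operatorname{supp}(S)\,X^*\operatorname{supp}(P)$. Since $\pi(A^*)=\infty$, the set $X^*$ has infinite $\pi$-mass.

Take an alphabet $Z$ with one letter for each word of $C$, counted with multiplicity, and let $\varphi:Z^*\to A^*$ be the corresponding morphism. Suppose that $\varphi(u)=\varphi(v)$ with $u\ne v$. Neither of $u,v$ is a prefix of the other, because $\varphi$ erases no letter. So $uv$ and $vu$ are distinct words of the same length $n$ with the same image.

It follows that the set $X^n=\varphi(Z^n)$ has mass $\theta<\pi(C)^n=1$. Since $\pi(X)\le1$, the mass of $X^*$ is at most $n\sum_{j\ge0}\theta^j<\infty$. This is a contradiction.

Thus $\varphi$ is injective, so $C$ has no repeated words and is a code. It is maximal by the Kraft–McMillan inequality. ∎

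**Lemma 4.** *Let $C$ be a finite maximal code. If $C$ is commutatively prefix, or satisfies (1) with $P,S\ge0$, then $F_C\ge0$.*

*Proof.* In the second case $F_C=\overline P\,\overline S\ge0$.

In the first case, let $\overline C=\overline X$ with $X$ a prefix code. Then $\pi(X)=\pi(C)=1$. Both sides of (2) therefore have mass $1$, so they are equal. Hence $F_C=\overline T\ge0$. ∎

## 3. The construction

Fix distinct letters $a,b\in A$. Define four words
$$y=a^2b^3,\qquad r=bab^6,\qquad d=b^2ab^4,\qquad k=d\,y\,ba^2\,ra,$$
and four polynomials
$$U=Aa^2,\qquad W=1+U,\qquad H=b^3AW+rb+k,\qquad S=W+a^2H.$$
Note that $S\ge W\ge1$ and $S\ge yAW$.

The polynomial $S$ is fixed from now on. For $P,Q\in\mathbb Z\langle A\rangle$ put
$$\Gamma(P)=1+P(A-1)S,\qquad \Delta(Q)=S+Q(A-1)S.$$
For every polynomial $D$ we then have
$$\Gamma(P+DQ)=\big(\Gamma(P)-DS\big)+D\,\Delta(Q). \tag{3}$$
So if $\Delta(Q)\ge0$, a translate of $S$ inside $\Gamma(P)$ can be replaced by the same translate of $\Delta(Q)$.

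### 3.1. Standard codes

Put
$$E=b^3A+rb+k,\qquad B=U+a^2E.$$
Since $S\ge W\ge 1$, we have $ES\ge H$.

The set $E+ra$ is a prefix code. Indeed, it consists of the three prefix codes $b^3A$, $\{ra,rb\}$ and $\{k\}$, whose words begin with $bbb$, $bab$ and $bba$ respectively. The same holds with $d$ in place of $k$. The words of $a^2E$ begin with $aab$, and the words of $U$ are $caa$ for $c\in A$. Comparing the first three letters, we see that
$$B_0=B+b^3A+rb+d\qquad\text{and}\qquad B_1=B+E+ra$$
are prefix codes. Let $T_0$ and $T_1$ be their sets of proper prefixes.

**Lemma 5.** *Let $X$ be a finite set, disjoint from $B$, such that $B+X$ is a prefix code. Let $T$ be the set of proper prefixes of the words of $B+X$. Then $\Gamma(T)\ge XS$.*

*Proof.* By (2),
$$\Gamma(T)=1-S+\big(1+T(A-1)\big)S\ \ge\ (1-S+BS)+XS.$$
Moreover,
$$1-S+BS=U(S-1)+a^2(ES-H)\ge0. \qquad ∎$$

In particular,
$$\Gamma(T_0)-dS\ \ge\ (b^3A+rb)S\ \ge\ H-k, \tag{4}$$
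$$\Gamma(T_1)\ \ge\ (E+ra)S\ \ge\ H+ra. \tag{5}$$

### 3.2. The reverse switch

**Lemma 6.** *For each $c\in A$ let $P_c\in\mathbb Z\langle A\rangle$, and put*
$$Q=y\Big(\sum_{c\in A}ca^2P_c-1\Big).$$
*Then*
$$\Delta(Q)\ \ge\ y\sum_{c\in A}ca^2\big(\Gamma(P_c)-H\big).$$

*Proof.* We have $P_c(A-1)S=\Gamma(P_c)-1$ and $\sum_c ca^2=U$. Therefore
$$\Delta(Q)=S+y\Big(\sum_c ca^2\,\Gamma(P_c)-U-AS+S\Big).$$
Substituting $AS=AW+UH$ and $S-U=1+a^2H$ gives
$$\Delta(Q)=(S-yAW)+y(1+a^2H)+y\sum_c ca^2\big(\Gamma(P_c)-H\big).$$
The first two summands are nonnegative. ∎

### 3.3. Two nested switches

**First switch.** Put
$$Q_1=y(UT_1-1),\qquad P_1=T_0+dQ_1.$$
Apply Lemma 6 with $P_c=T_1$ for every $c$. By (5),
$$\Delta(Q_1)\ge y\,U\,ra\ge y\,ba^2\,ra.$$
By (3), (4) and the definition of $k$,
$$\Gamma(P_1)\ \ge\ (H-k)+d\,y\,ba^2\,ra=H. \tag{6}$$

**Second switch.** Put
$$Q_2=y\big(a^3P_1+(U-a^3)T_1-1\big).$$
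Apply Lemma 6 with $P_a=P_1$, and with $P_c=T_1$ for $c\ne a$. By (5) and (6),
$$\Delta(Q_2)\ge0. \tag{7}$$

**The code.** Choose a set $D\subset ab\{a,b\}^*$ of $N$ words that all have the same commutative image $\delta$, of degree $\ell\ge21$. For example, take any $\ell\ge\max(21,N+2)$ and the words $ab\,b^iab^{\ell-3-i}$ with $0\le i<N$.

Every word of $B$ has length at least three, and none begins with $ab$. So $B+D$ is a prefix code. Let $T$ be its set of proper prefixes, and define
$$P=T+DQ_2,\qquad C=1+P(A-1)S.$$

**Proposition 7.** *$C$ is a finite maximal code over $A$.*

*Proof.* By (3), $C=(\Gamma(T)-DS)+D\,\Delta(Q_2)$. The first summand is nonnegative by Lemma 5, and the second by (7). Both $P$ and $S$ have constant term $1$, so Lemma 3 applies. ∎

## 4. The negative coefficient

We compute the coefficient in $F_C=\overline P\,\overline S$ of a monomial in $a$ and $b$. For this purpose all other letters may be set to zero, which gives exactly the construction over $\{a,b\}$. So assume $A=\{a,b\}$.

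A word has *type* $(i,j)$ if it contains $i$ letters $a$ and $j$ letters $b$. For a polynomial $X$, let $X[i,j]$ denote the coefficient of $a^ib^j$ in $\overline X$. Written out,
$$k=b^2\,a\,b^4\,a^2\,b^4\,a^2\,b\,a\,b^6\,a.$$
The words $y$, $r$, $d$, $k$ have types $(2,3)$, $(1,7)$, $(1,6)$, $(7,17)$ respectively.

The set $S=W+yAW+a^2rb+a^2k$ has eleven words, with the following types.

| part of $S$ | types |
|---|---|
| $W$ | $(0,0),\ (3,0),\ (2,1)$ |
| $yAW$ | $(3,3),\ (2,4),\ (6,3),\ (5,4),\ (5,4),\ (4,5)$ |
| $a^2rb$ | $(3,8)$ |
| $a^2k$ | $(9,17)$ |

Let $k^-$ be $k$ without its last letter. The set $T_0$ consists of all prefixes of the six words
$$b^3,\quad a^2b^3,\quad r,\quad a^2r,\quad b^2ab^3,\quad a^2k^-,$$
including these words themselves. The set $T_1$ consists of $T_0$ and the prefixes of $k^-$. The next table lists, for each $i$, all $j$ such that the type $(i,j)$ occurs.

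| $i$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|---|
| in $T_0$ | 0–3 | 0–7 | 0–3 | 1–7 | 6 | 6–10 | 10 | 10–11 | 11–17 |
| in $T_1\setminus T_0$ | none | 6 | 6 | 6–10 | 10 | 10–11 | 11–17 | none | none |

**Lemma 8.** *We have*
$$(T_1S)[0,8]=0,\quad (T_1S)[1,7]=1,\quad (T_0S)[6,17]=0,\quad (T_1S)[7,16]=0.$$

*Proof.* Every nonempty word of $S$ contains at least two letters $a$. So the first two coefficients equal $T_1[0,8]$ and $T_1[1,7]$. The set $T_1$ has no word of type $(0,8)$, and its only word of type $(1,7)$ is $r$.

For the last two coefficients, we subtract each type $s$ occurring in $S$. The type $(9,17)$ has too many letters $a$ to contribute. The others give:

| $s$ | $(6,17)-s$ | $(7,16)-s$ |
|---|---|---|
| $(0,0)$ | $(6,17)$ | $(7,16)$ |
| $(3,0)$ | $(3,17)$ | $(4,16)$ |
| $(2,1)$ | $(4,16)$ | $(5,15)$ |
| $(3,3)$ | $(3,14)$ | $(4,13)$ |
| $(2,4)$ | $(4,13)$ | $(5,12)$ |
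| $(6,3)$ | $(0,14)$ | $(1,13)$ |
| $(5,4)$ | $(1,13)$ | $(2,12)$ |
| $(4,5)$ | $(2,12)$ | $(3,11)$ |
| $(3,8)$ | $(3,9)$ | $(4,8)$ |

No type in the middle column occurs in $T_0$, and no type in the right column occurs in $T_1$. ∎

**Proof of Theorem 1.** Expanding the definition of $Q_2$ gives
$$Q_2=y\big(-1-a^3dy+a^3dy\,(a^3+ba^2)\,T_1+a^3T_0+ba^2T_1\big).$$
The word $y$ has type $(2,3)$ and the word $a^3dy$ has type $(6,9)$. Hence, by Lemma 8,
$$
\begin{aligned}
(Q_2S)[11,20]&=-S[9,17]-S[3,8]+(T_1S)[0,8]+(T_1S)[1,7]\\
&\qquad+(T_0S)[6,17]+(T_1S)[7,16]\\
&=-1-1+0+1+0+0=-1.
\end{aligned}
$$

Now
$$F_C=\overline{TS}+N\delta\,\overline{Q_2S}.$$
The longest word of $S$, and also of $B$, is $a^2k$, which has length $26$. Since $\ell\ge21$,
$$\deg(TS)\le\max(25,\ell-1)+26<\ell+31.$$
The monomial $\delta\,a^{11}b^{20}$ has degree $\ell+31$, so it does not occur in $\overline{TS}$. Its coefficient in $F_C$ is therefore $-N$.

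By Proposition 7, $C$ is a finite maximal code. The remaining assertions follow from Lemma 4. ∎

**Example.** Take $A=\{a,b\}$ and $D=\{ab^{20}\}$. The monomial with coefficient $-1$ is $a^{12}b^{40}$. Here $|T_0|=48$, $|T_1|=65$ and $|T|=55$. At $a=b=1$, the polynomials $Q_1$, $P_1$, $Q_2$, $P$ take the values $129$, $177$, $241$, $296$. Hence $|C|=1+296\cdot11=3257$.

## 5. Unequal letter costs

**Proof of Corollary 2.** Let $C$ be a binary code given by Theorem 1, and choose an integer $M>\deg F_C$. The substitution $a=z$, $b=z^M$ sends distinct monomials of $F_C$ to distinct powers of $z$. So $F_C(z,z^M)$ has a negative coefficient.

Give $a$ the cost $1$ and $b$ the cost $M$, and write $\kappa(w)$ for the total cost of a word $w$. Let $t\in(0,1)$ satisfy $t+t^M=1$. Consider the source with one symbol for each $c\in C$, having probability $p_c=t^{\kappa(c)}$. These probabilities sum to $1$, by (1).

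Let $c\mapsto x_c$ be any uniquely decipherable encoding of this source. The Kraft–McMillan inequality gives $\sum_c t^{\kappa(x_c)}\le1$. By Gibbs' inequality,
$$\sum_c p_c\,\kappa(x_c)\ \ge\ \frac{\sum_c p_c\log(1/p_c)}{\log(1/t)}=\sum_c p_c\,\kappa(c),$$
with equality only if $\kappa(x_c)=\kappa(c)$ for all $c$. The code $C$ itself attains this bound.

Suppose that a prefix code $X=\{x_c\}$ attains it too, and let $T'$ be its set of proper prefixes. Then $X$ has mass $1$ for the distribution $(t,t^M)$, so (2) forces $X=1+T'(A-1)$. Substitute $a=z$ and $b=z^M$. Since $X$ and $C$ have the same costs, we obtain
$$F_C(z,z^M)=\overline{T'}(z,z^M).$$
The right side has nonnegative coefficients, a contradiction. ∎

## 6. A final remark

Setting all letters but one to zero shows that our codes contain $a^6$ and $b^2$. So both conjectures fail even for codes containing the square of a letter. The triangle conjecture for finite maximal codes is weaker than both, and it is known to hold for letters of these orders [3, 6]. It is not settled by this paper.
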